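# Uniform isoperimetric and logarithmic Sobolev inequalities for interacting conservative spin systems with rough, inhomogeneous single-site potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study real spins with fixed mean. The single-site potentials are bounded measurable perturbations of uniformly convex functions and may differ from site to site. The spins interact through a quadratic form subject to a spectral condition whose threshold cannot be raised. We prove that the canonical ensemble satisfies a Gaussian isoperimetric inequality, and hence a logarithmic Sobolev inequality (LSI), uniformly in the system size and the mean spin. This removes the derivative bound from the theorem of Menz and Otto and answers their questions on inhomogeneous and on interacting systems. Stochastic localization reduces the problem to an $L^1$ covariance estimate. We derive that estimate from an identity for Stein kernels and from a Lipschitz image of a product measure that is dominated by the canonical ensemble.

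## 1. Introduction and main result

Let $N\ge2$. Given single-site potentials $\psi_i:\mathbb R\to\mathbb R$ and a symmetric $N\times N$ matrix $J$, consider the Hamiltonian
$$H(x):=\sum_{i=1}^N\psi_i(x_i)-\frac12\langle x,Jx\rangle .$$
The configurations with mean spin $m$ form the hyperplane
$$X_{N,m}:=\Big\{x\in\mathbb R^N:\ \frac1N\sum_{i=1}^Nx_i=m\Big\},$$
on which gradients are taken in the Euclidean structure of $\mathbb R^N$. The canonical ensemble is the probability measure on $X_{N,m}$ given by
$$\mu_{N,m}(dx):=\frac1Z\exp(-H(x))\,dx_1\cdots dx_{N-1}.$$
We write $\mu(f)$ for $\int f\,d\mu$.

**Definition 1.1 (LSI).** A probability measure $\mu$ on a Euclidean space satisfies the LSI with constant $\varrho>0$ if, for all smooth $f>0$,
$$\mu(f\log f)-\mu(f)\log\mu(f)\le\frac1{2\varrho}\,\mu\Big(\frac{|\nabla f|^2}{f}\Big).$$

Varadhan [25] asked which potentials give $\mu_{N,m}$ a spectral gap that is uniform in $N$ and $m$. For identical, noninteracting spins, Caputo [11] obtained such a gap for a class of super-quadratic potentials. The uniform LSI for $C^2$-bounded perturbations of a quadratic potential is due to Landim, Panizo and Yau [20]; see also [12, 17]. It was conjectured to hold for bounded perturbations of uniformly convex potentials, and the following was proved in [23].

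**Theorem 1.2 (Menz and Otto).** *Let $J=0$ and $\psi_i=V+b$ for all $i$, where $\inf V''>0$ and both $b$ and $b'$ are bounded. Then $\mu_{N,m}$ satisfies the LSI with a constant independent of $N$ and $m$.*

This theorem has three restrictions.

- *Regularity.* The bound on $b'$ excludes even smooth bounded perturbations such as $x^2+\sin(x^2)$.
- *Homogeneity.* Site-dependent potentials are left open in [23, Remark 2.8]. Fathi and Menz [16] treated $\psi_i(x)=\psi(x)+a_ix$ with a $C^2$-bounded perturbation and a constant depending on $\max_i|a_i|$.
- *No interaction.* Weak interactions are posed as a question in [23, Section 1]. Menz [22] handled them for perturbed quadratic potentials. The uniform result of Barthe and Milman [3] requires $\psi''$ to be bounded above and not too negative, and its constant depends on the Hilbert–Schmidt norm of $J$.

We remove all three restrictions. We also strengthen the conclusion to Bobkov's form [7] of the Gaussian isoperimetric inequality. Let $\mathcal I$ be the standard normal density composed with the standard normal quantile function, so that $\mathcal I\mathcal I''=-1$ on $(0,1)$.

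**Definition 1.3 (GI).** A probability measure $\mu$ satisfies the Gaussian isoperimetric inequality (GI) with constant $\varrho>0$ if, for all Lipschitz $f$ with values in $[0,1]$,
$$\mathcal I(\mu(f))\le\mu\Big(\sqrt{\mathcal I(f)^2+\varrho^{-1}|\nabla f|^2}\Big).$$

The GI implies the LSI with the same constant (Theorem A.1). A converse is known under a lower bound on the Hessian of $H$ [1], which we do not assume. Our hypothesis on the potentials is that, for some $\lambda>0$ and $B\ge0$,
$$\psi_i=V_i+b_i,\qquad V_i(x)-\tfrac\lambda2x^2\ \text{is convex},\qquad b_i\ \text{is Borel},\qquad 0\le b_i\le B. \tag{1}$$
Define
$$\Lambda_i(\sigma):=\log\int e^{\sigma x-\psi_i(x)}dx,\qquad \chi:=\max_i\sup_{\sigma\in\mathbb R}\Lambda_i''(\sigma).$$
Thus $\chi$ is the largest variance of a single spin in an external field. Comparison with the convex part gives $\chi\le e^B/\lambda$.

**Theorem 1.4.** *Assume (1). Assume also that, for some $\beta\ge0$ and $\varepsilon>0$,*
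$$0\le\langle y,Jy\rangle\le\beta|y|^2\quad\text{for all }y\in X_{N,0},\qquad\text{and}\qquad\beta\chi\le1-\varepsilon. \tag{2}$$
*Then $\mu_{N,m}$ satisfies the GI and the LSI with a constant $\varrho>0$ depending only on $\lambda,B,\beta,\varepsilon$. For $J=0$ one can take $\varrho=c\lambda e^{-CB}$, where $c,C>0$ are universal.*

**Remark 1.5 (Fields and weak interactions).** Adding linear terms to the $\psi_i$ changes neither (1) nor $\chi$, so $\varrho$ is uniform over all external fields. The sign condition in (2) is a normalization, because $H$ is unchanged if we add $j\,\mathrm{id}$ to $J$ and $jx^2/2$ to each $\psi_i$. In particular, every symmetric $J$ with operator norm at most $\lambda e^{-B}/4$ is covered.

**Remark 1.6 (Sharpness).** The condition $\beta\chi<1$ is the one under which the method of Bauerschmidt and Bodineau [4] gives the LSI without a conservation law. Its threshold cannot be raised. To see this, take $\psi_i(x)=x^4+rx^2$, for which $\chi=\Lambda_i''(0)$ by the GHS inequality [14]. Let $N$ be even, $m=0$, $e_i=(-1)^i/\sqrt N$ and $J=\beta\,e\otimes e$. For $\beta=0$, the local central limit theorem shows that $y=\langle e,x\rangle$ converges in law to a centered Gaussian of variance $\chi$. The interaction reweights this law by $e^{\beta y^2/2}$. If $\beta\chi\ge1$, the normalization diverges by Fatou's lemma. The reweighted law is symmetric and its mass leaves every bounded interval, so the spectral gap tends to zero.

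Exponential dependence on $B$ is also unavoidable, as shown by $N=2$, $m=0$ and $\psi_i(x)=x^2/2+B1_{\{|x|<1\}}$.

**Remark 1.7 (Kawasaki dynamics).** Suppose the sites form a lattice cube of side $L$. The components of $\nabla f$ sum to zero, so $\sum_{i\sim j}(\partial_if-\partial_jf)^2\ge cL^{-2}|\nabla f|^2$. Theorem 1.4 therefore gives the LSI for Kawasaki dynamics with the diffusive constant $c\varrho L^{-2}$.

Two related results lie outside our setting. Kwon and Menz [19] allow strong finite-range interactions on the one-dimensional lattice, for perturbed quadratic potentials. Bauerschmidt, Bodineau and Dagallier [5] treat conservative Ising models under the analog of $\beta\chi<1/2$. The recent dimension-free inequalities for log-concave measures [6, 24] do not apply here, since $\sum_ib_i(x_i)$ may be discontinuous and oscillate by an amount of order $N$.

The coarse-graining argument of [23] differentiates the potentials, so we take a different route. We use Eldan's stochastic localization [13] twice.

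1. The first use gives a Cheeger inequality. We construct a measure that is dominated by the canonical ensemble and is a Lipschitz image of a product measure, and we follow it continuously along the localization. The construction adapts a device from conditional Monte Carlo simulation [15, 21]: fix the quantiles of all spins, and tune a common field until the constraint holds.
2. An identity for Stein kernels upgrades the Cheeger inequality to an $L^1$ covariance estimate. The second use of localization, with a submartingale of Barthe and Maurey [2], turns this estimate into the GI.

The interaction is then added by the Gaussian decomposition of [4, 5]. A two-sided bound on the canonical partition function lets us reach the threshold $\beta\chi=1$.

Section 2.1 deduces Theorem 1.4 from auxiliary results, most of which are proved in Section 2.2. The Cheeger inequality and the bound on the partition function are proved in Section 3. The Appendix lists the known results that we use.

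## 2. Localization approach

### 2.1. Proof of the main result

By rescaling we assume $\lambda=1$. From now on,
$$a\lesssim b\quad\text{means}\quad a\le Ce^{CB}b\ \text{ with a universal constant }C,$$
and $a\sim b$ means $a\lesssim b\lesssim a$. A *free ensemble* is a canonical ensemble with $J=0$ whose potentials satisfy (1) with $\lambda=1$. It is *smooth* if all $V_i$ and $b_i$ are smooth.

A free ensemble can be centered as follows. Each $\Lambda_i'$ is an increasing bijection of $\mathbb R$, so there is a unique $\sigma_*$ with $\sum_i\Lambda_i'(\sigma_*)=Nm$. Put
$$m_i:=\Lambda_i'(\sigma_*),\qquad s_i^2:=\Lambda_i''(\sigma_*),\qquad\Sigma^2:=\sum_is_i^2,$$
$$\rho_i(x):=\exp\big(\sigma_*(x+m_i)-\psi_i(x+m_i)-\Lambda_i(\sigma_*)\big).$$
The probability density $\rho_i$ has mean zero and variance $s_i^2$, and its potential satisfies (1). Let $g:=\rho_1*\cdots*\rho_N$, which is continuous. After translation by $-(m_1,\dots,m_N)$, the ensemble takes the *centered form*
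$$\mu(dx)=\frac1{g(0)}\prod_{i=1}^N\rho_i(x_i)\,dx_1\cdots dx_{N-1}\qquad\text{on }X_{N,0}. \tag{3}$$

The proof of Theorem 1.4 has two main ingredients. The first is a high-dimensional relative, for linear observables, of the asymmetric Brascamp–Lieb inequality [23, Lemma 2.11].

**Proposition 2.1 (Covariance estimate).** *There is $K\lesssim1$ such that, for every free ensemble $\mu$ and every bounded Lipschitz $f$,*
$$|\operatorname{cov}_\mu(f,x)|\le K\,\mu(|\nabla f|).$$

**Proposition 2.2 (Local limit bound).** *Every free ensemble satisfies $g(0)\sim1/\Sigma$.*

We also need some one-dimensional estimates. The *Stein kernel* of a positive probability density $\rho$ with mean $\bar x$ is
$$\tau(x):=\frac1{\rho(x)}\int_x^\infty(y-\bar x)\rho(y)\,dy.$$

**Lemma 2.3.** *Let $\rho\propto e^{-V-b}$, with $V,b$ as in (1) and $\lambda=1$. Let $\bar x$, $s^2$, $\Phi$ and $\tau$ be its mean, variance, distribution function and Stein kernel. Put $q:=\min(\Phi,1-\Phi)$, and let $\hat\tau$ be the Stein kernel of $\rho_c\propto e^{-V}$. There are constants $1\le C_1,C_2\lesssim1$, depending only on $B$, such that:*

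*(i) $s\lesssim1$, $\ \rho\lesssim1/s$ and $\int e^{|x-\bar x|/(C_1s)}\rho(x)\,dx\le4$.*

*If $V$ and $b$ are smooth, then also:*

*(ii) $(q/\rho)^2\lesssim\tau\lesssim s^2+(x-\bar x)^2$.*

*(iii) $\tau\sim\hat\tau\le1$.*

*(iv) If $\bar x=0$, then $-C_2-x_+\le\hat\tau'(x)\le C_2+x_-$ for all $x$, and $xV'(x)\ge0$ for $|x|\ge C_2$.*

We use stochastic localization in the following standard form; see [13, 18]. Let $\xi$ have law $\mu$, let $W$ be an independent Brownian motion in $\mathbb R^N$, and put $Y_t:=t\xi+W_t$. The conditional law of $\xi$ given $(Y_s)_{s\le t}$ is
$$\mu_t(dx)\propto\exp\big(\langle Y_t,x\rangle-\tfrac t2|x|^2\big)\,\mu(dx).$$
For bounded Borel $\varphi$, the process $\mu_t(\varphi)$ is a continuous martingale with
$$d\mu_t(\varphi)=\langle\operatorname{cov}_{\mu_t}(\varphi,x),d\widetilde W_t\rangle,\qquad\mu_t(\varphi)\to\varphi(\xi)\quad\text{a.s.} \tag{4}$$
Here $\widetilde W$ is a Brownian motion in the filtration of $Y$. The convergence holds because $Y_t/t\to\xi$. If $\mu$ is a free ensemble, then so is $\mu_t$, with the same $B$ and with convexity constant $1+t$.

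**Proof of Theorem 1.4.** By Theorem A.1, it suffices to prove the GI.

*Step 1: the case $J=0$.* Let $f$ be Lipschitz with values in a compact subinterval of $(0,1)$; the general case follows by approximation. Set
$$M_t:=\mu_t(f),\qquad G_t:=\mu_t(|\nabla f|),\qquad A_t:=\frac{K^2t}{1+t}.$$
Write $dM_t=\langle p_t,d\widetilde W_t\rangle$ and $dG_t=\langle r_t,d\widetilde W_t\rangle$. Proposition 2.1, applied to $\mu_t$ in the variable $\sqrt{1+t}\,x$, gives
$$|p_t|^2\le\frac{K^2}{(1+t)^2}G_t^2=A_t'G_t^2.$$
Following [2], consider $\Psi_t:=(\mathcal I(M_t)^2+A_tG_t^2)^{1/2}$. By Itô's formula and $\mathcal I\mathcal I''=-1$, its drift is
$$\frac{A_t'G_t^2-|p_t|^2}{2\Psi_t}+\frac{A_t}{2\Psi_t^3}\big|\mathcal I'(M_t)G_t\,p_t-\mathcal I(M_t)\,r_t\big|^2\ge0.$$
So $\Psi$ is a bounded submartingale. By (4), the inequality $\Psi_0\le\mathbb E\Psi_\infty$ is the GI with constant $K^{-2}$.

*Step 2: decomposition of the interacting measure.* Let $\Pi$ be the orthogonal projection onto $X_{N,0}$ and put $Q:=(\Pi J\Pi)^{1/2}$, so that $\|Q\|^2\le\beta$. On $X_{N,m}$, the function $\langle x,Jx\rangle-|Qx|^2$ is affine. Absorbing it into the $\psi_i$, we may assume $J=Q^2$.

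For $h\in\mathbb R^N$, let $\mu^h$ be the free ensemble with potentials $\psi_i(x)-h_ix$, and let $\mathcal Z(h)$ be its normalization constant. Writing $e^{|Qx|^2/2}$ as a Gaussian integral gives
$$\mu_{N,m}=\int_{\mathbb R^N}\mu^{Qy}\,\pi(dy),\qquad\pi(dy)\propto e^{-|y|^2/2}\mathcal Z(Qy)\,dy. \tag{5}$$
The next step shows in particular that these measures can be normalized.

*Step 3: the GI for $\pi$.* Let $\sigma_*,s_i,\Sigma,g$ now refer to $\mu^h$. Then
$$\mathcal Z(h)=g(0)e^{P(h)},\qquad P(h):=\sum_i\Lambda_i(h_i+\sigma_*)-Nm\sigma_*.$$
Proposition 2.2 gives $\mathcal Z(h)\sim e^{P(h)}/\Sigma(h)$.

Fix a unit vector $a$ and put $\bar a:=\sum_is_i^2a_i/\Sigma^2\in[-1,1]$. Differentiating $\sum_i\Lambda_i'(h_i+\sigma_*)=Nm$ gives $\partial_a\sigma_*=-\bar a$. Since $\partial_iP=\Lambda_i'(h_i+\sigma_*)$, we obtain
$$\partial_a^2P=\sum_is_i^2a_i^2-\Sigma^2\bar a^2\le\chi.$$
Lemma 2.3(i) gives $|\Lambda_i'''(h_i+\sigma_*)|\lesssim s_i^3$, and hence
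$$|\partial_a\log\Sigma|=\frac1{2\Sigma^2}\Big|\sum_i\Lambda_i'''(h_i+\sigma_*)(a_i-\bar a)\Big|\lesssim\sqrt\chi.$$
Thus $y\mapsto\log\Sigma(Qy)$ has Lipschitz constant $L\lesssim\sqrt{\beta\chi}\le1$.

Up to a factor $\sim1$, the unnormalized density of $\pi$ is $e^{-E_1-E_2}$, where
$$E_1(y):=\Big(\frac12-\frac\varepsilon4\Big)|y|^2-P(Qy),\qquad E_2(y):=\frac\varepsilon4|y|^2+\log\Sigma(Qy).$$
By (2), $\operatorname{Hess}E_1\ge\varepsilon/2$. For any convex combination $y=\sum_k\theta_ky_k$,
$$\sum_k\theta_kE_2(y_k)-E_2(y)\ge\sum_k\theta_k\Big(\frac\varepsilon4|y_k-y|^2-L|y_k-y|\Big)\ge-\frac{L^2}\varepsilon.$$
So $E_2$ is within $L^2/\varepsilon$ of its convex envelope. Theorem A.2 now shows that $\pi$ satisfies the GI with a constant $\varrho_\pi$ depending only on $B$ and $\varepsilon$.

*Step 4: conclusion.* Let $f$ be Lipschitz with values in $[0,1]$, and put $F(y):=\mu^{Qy}(f)$. By Proposition 2.1,
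$$|\nabla F(y)|=|Q\operatorname{cov}_{\mu^{Qy}}(f,x)|\le\sqrt\beta\,K\,\mu^{Qy}(|\nabla f|).$$
Bounding $\mathcal I(F)$ by Step 1 and using Minkowski's inequality, we get
$$\sqrt{\mathcal I(F)^2+\varrho_\pi^{-1}|\nabla F|^2}\le\mu^{Qy}\Big(\sqrt{\mathcal I(f)^2+K^2(1+\beta/\varrho_\pi)|\nabla f|^2}\Big).$$
Integrate against $\pi$ and use Step 3 and (5). This gives the GI for $\mu_{N,m}$ with $\varrho^{-1}=K^2(1+\beta/\varrho_\pi)$. ∎

### 2.2. Proof of auxiliary results

It suffices to prove Propositions 2.1 and 2.2 for smooth ensembles. Indeed, convolve $V_i$ and $b_i$ with even, compactly supported mollifiers. This preserves (1), and the new potentials are at least $V_i$ and converge to $\psi_i$ almost everywhere. By dominated convergence, the ensembles converge in total variation and their normalization constants converge. The functions $\Lambda_i$ converge locally uniformly with their derivatives. Hence $\sigma_*$, $\Sigma$ and $g(0)$ converge, as do both sides of the covariance estimate.

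Proposition 2.1 follows from the next two statements. The first is proved in Section 3.

**Theorem 2.4 (Cheeger inequality).** *For every smooth free ensemble $\mu$ and every bounded Lipschitz $f$,*
$$\mu(|f-\mu(f)|)\lesssim\mu(|\nabla f|).$$

**Proposition 2.5.** *Let $\mu$ be a smooth free ensemble in centered form, and let $\ell(x)=\langle a,x\rangle$ with $|a|=1$. For every bounded Lipschitz $f\ge0$,*
$$\mu(f|\ell|)\lesssim\mu(|\nabla f|+f).$$

**Proof of Proposition 2.1.** We may assume that $\mu$ is smooth and centered. Apply Proposition 2.5 to $|f-\mu(f)|$ and then use Theorem 2.4:
$$|\operatorname{cov}_\mu(f,\ell)|\le\mu(|f-\mu(f)|\,|\ell|)\lesssim\mu(|\nabla f|).$$
Now take the supremum over $a$. ∎

We turn to Proposition 2.5. Let $V_i,b_i,\tau_i,\hat\tau_i$ refer to the centered density $\rho_i$. Functions with index $i$ are evaluated at $x_i$. Put
$$T:=\sum_i\tau_i,\qquad\hat T:=\sum_i\hat\tau_i\sim T,\qquad D_iu:=\frac{(u\rho_i)'}{\rho_i},\qquad\omega(r):=\min(r_+,1).$$
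By definition, $D_i\tau_i=-x_i$.

For $i\ne j$, the derivative $\partial_i-\partial_j$ is tangent to $X_{N,0}$. For locally Lipschitz functions $\alpha(x_i)$ and $u(x_j)$, and Lipschitz $G$ with compact support in $X_{N,0}$, integration by parts in (3) gives
$$\mu\big(\alpha u\,(\partial_i-\partial_j)G\big)=\mu\big(G\,(\alpha D_ju-uD_i\alpha)\big). \tag{6}$$
With Stein kernels in (6), we will obtain an exact identity carrying the weight $T$. We cannot control derivatives of $T$, so we divide by $\hat T$ instead. This produces an error from the large spins, which the next lemma controls.

**Lemma 2.6.** *There is $L_0\lesssim1$ such that $R(x):=\sum_i|x_i|1_{\{|x_i|>L_0\}}$ satisfies*
$$\mu\Big(\frac{fR}{1+T}\Big)\lesssim\mu(|\nabla f|+f)$$
*for all compactly supported Lipschitz $f\ge0$.*

**Proof of Proposition 2.5.** By a cutoff argument we may assume that $f$ has compact support. Take $\alpha=\tau_i$ and $u=\tau_j$ in (6), multiply by $a_i$, and sum over $i$ and $j$. The terms with $i=j$ vanish on both sides. Since $\sum_jx_j=0$, the result is
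$$\mu(TG\ell)=\mu\big(T\langle v,\nabla G\rangle\big), \tag{7}$$
where
$$v_i:=\tau_i(a_i-\tilde a),\qquad\tilde a:=\frac1T\sum_j\tau_ja_j.$$
The field $v$ is tangent to $X_{N,0}$, and $|v_i|\le2\tau_i$. Moreover, by Lemma 2.3(iii),
$$|v|^2\le\max_j\tau_j\sum_i\tau_i(a_i-\tilde a)^2\le\max_j\tau_j\sum_i\tau_ia_i^2\lesssim1.$$

Let $\theta(r):=\omega(r)-\omega(-r)$ and take $G=f\theta(\ell)/\hat T$ in (7). Using $r\theta(r)\ge(|r|-1)_+$, $|\theta'|\le1$ and $T\sim\hat T$, we find
$$\mu(f|\ell|)\lesssim\mu(|\nabla f|+f)+\mu\Big(f\sum_i\frac{\tau_i}T|\hat\tau_i'|\Big).$$
Because $\tau_i\le T$ and $\tau_i\lesssim1$, we have $\tau_i/T\lesssim1/(1+T)$. By Lemma 2.3(iv), $|\hat\tau_i'|\lesssim1+|x_i|$. Therefore
$$\sum_i\frac{\tau_i}T|\hat\tau_i'|\lesssim1+\frac R{1+T},$$
and Lemma 2.6 completes the proof. ∎

**Proof of Lemma 2.6.** The idea is to push a large spin outward and let all the other spins compensate.

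*Step 1: the compensating functions.* We construct positive, locally Lipschitz functions $u_j,\hat u_j$ such that, almost everywhere,
$$\tau_j\le u_j\sim\hat u_j\le1,\qquad(\hat u_j')_+\lesssim1,\qquad D_ju_j\ge-x_j-u_j. \tag{8}$$
We drop the index. Let $L:=\max(C_2,e^B)$ and $\eta(x):=\omega(-x-L)$, and set
$$u:=(1+\omega(-x))\,\tau+e^b\eta,\qquad\hat u:=(1-\eta)\hat\tau+\eta.$$
Since $\hat\tau\le1$, we have $\max(\hat\tau,\eta)\le\hat u\le\min(1,\hat\tau+\eta)$. This gives the first claim in (8).

Since $\eta'\le0$, and $\eta=1$ on $(-\infty,-L-1]$, Lemma 2.3(iv) gives
$$\hat u'=(1-\eta)\hat\tau'+(1-\hat\tau)\eta'\le C_2+L+1.$$

Finally, $e^b\rho\propto e^{-V}$, so
$$Du=-x+|x|\,\omega(-x)-\omega'(-x)\,\tau+e^b\eta'-e^bV'\eta.$$
The last term is nonnegative by Lemma 2.3(iv), and the third is at least $-u$. The second and fourth have a nonnegative sum, because $e^b\eta'\ge-e^B1_{\{x\le-L\}}$. This proves (8).

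*Step 2: one large spin.* Put $U_i:=\sum_{j\ne i}u_j$ and $\hat U_i:=\sum_{j\ne i}\hat u_j$. By (8), there is a constant $1\le L_1\lesssim1$, depending only on $B$, with
$$\frac1{\hat U_i}\sum_{j\ne i}u_j\hat u_j'\le L_1.$$
Set $L_0:=L_1+1$ and $\alpha_i:=\omega(x_i-L_1)\tau_i$. Then
$$-D_i\alpha_i\ge x_i1_{\{x_i>L_0\}}-\tau_i.$$

Extend $f$ to be constant in the direction normal to $X_{N,0}$. Let $\varphi:=f/(\Theta+\hat T)$, with a constant $\Theta\ge1$ to be chosen. Apply (6) with $\alpha_i$, $u_j$ and $G=\varphi/\hat U_i$, and sum over $j\ne i$. As $\hat U_i$ does not depend on $x_i$,
$$\begin{aligned}\mu\Big(\varphi\frac{U_i}{\hat U_i}(-D_i\alpha_i)\Big)&=\mu\Big(\frac{\alpha_i}{\hat U_i}\sum_{j\ne i}u_j(\partial_i-\partial_j)\varphi\Big)\\&\quad+\mu\Big(\frac{\varphi\alpha_i}{\hat U_i}\Big[\frac1{\hat U_i}\sum_{j\ne i}u_j\hat u_j'-\sum_{j\ne i}D_ju_j\Big]\Big).\end{aligned}$$
By (8) and the constraint $\sum_{j\ne i}x_j=-x_i$, the square bracket is at most $L_1-x_i+U_i$. This is at most $U_i$ wherever $\alpha_i\ne0$. Hence
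$$\mu\big(\varphi\,x_i1_{\{x_i>L_0\}}\big)\lesssim\mu\Big(\tau_i|\partial_i\varphi|+\frac{\tau_i}{U_i}\sum_{j\ne i}u_j|\partial_j\varphi|+\tau_i\varphi\Big). \tag{9}$$

*Step 3: summation.* When (9) is summed over $i$, the coefficient of $|\partial_j\varphi|$ is
$$w_j^+:=\tau_j+u_j\sum_{i\ne j}\frac{\tau_i}{U_i}.$$
These weights sum to $2T$. We claim that also $w_j^+\lesssim1$. Since $U_i\ge T-\tau_i$, the indices with $\tau_i\le T/2$ contribute at most $2u_j$ in total. There is at most one other index $i$, and it contributes at most $\tau_i$, because $u_j\le U_i$. This proves the claim.

Adding the same estimate for the reflected system $x\mapsto-x$, we obtain weights $0\le w_j\lesssim1$ with $\sum_jw_j=4T$ and
$$\mu(\varphi R)\lesssim\mu\Big(\sum_jw_j|\partial_j\varphi|+T\varphi\Big).$$
Now $|\partial_jf|\le|\nabla f|$ and $\sum_jw_j|\hat\tau_j'|\lesssim T+R$. Inserting the definition of $\varphi$ therefore gives
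$$\mu(\varphi R)\le C_3\,\mu(|\nabla f|+f)+\frac{C_3}\Theta\,\mu(\varphi R),$$
where $1\le C_3\lesssim1$ does not depend on $\Theta$. Choose $\Theta=2C_3$ and absorb the last term, which is finite. The lemma follows because $\Theta+\hat T\lesssim1+T$. ∎

**Proof of Lemma 2.3.** We have $e^{-B}\rho_c\le\rho\le e^B\rho_c$. Denoting the quantities of $\rho_c$ by a subscript $c$, it follows that $q\sim q_c$ and $s\sim s_c\le1$.

(i) Theorem A.3(a) gives $\rho\lesssim1/s$ and $q\le C_0s\rho$, with $1\le C_0\lesssim1$. To the right of the median we have $q'=-\rho$, so there
$$q(x+r)\le q(x)e^{-r/(C_0s)}\qquad(r\ge0). \tag{10}$$
The symmetric bound holds on the left. The mean and the median differ by at most $s$, so (i) holds with $C_1=2C_0$.

(ii) By reflection, assume that $x$ lies to the right of the median. By (10),
$$\tau(x)\rho(x)=(x-\bar x)q(x)+\int_x^\infty q\le q(x)\big(|x-\bar x|+C_0s\big).$$
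Together with $q\lesssim s\rho$, this gives the upper bound. For the lower bound we use the identity
$$\tau(x)\rho(x)=\iint_{y<x<z}(z-y)\rho(y)\rho(z)\,dy\,dz, \tag{11}$$
which is a form of the kernel representation in [23]. It yields
$$\tau(x)\rho(x)\ge q(x)\int_{-\infty}^x(x-y)\rho(y)\,dy\ge q(x)\frac{\Phi(x)^2}{2\sup\rho}\gtrsim s\,q(x).$$
Thus $\tau\gtrsim sq/\rho\gtrsim(q/\rho)^2$.

(iii) Identity (11) shows that $\tau\sim\hat\tau$. In (11) for $\rho_c$, use $z-y\le V'(z)-V'(y)$. The resulting integral equals $\rho_c(x)$, so $\hat\tau\le1$.

(iv) We have $\hat\tau'=V'\hat\tau-(x-\bar x_c)$. If $p:=V'(x)>0$, uniform convexity gives
$$p\,\hat\tau(x)\le\int_0^\infty p\big((x-\bar x_c)_++r\big)e^{-pr-r^2/2}dr\le(x-\bar x_c)_++1.$$
The final bound is trivial if $p\le0$. Hence $\hat\tau'\le1+(x-\bar x_c)_-$, and by reflection $\hat\tau'\ge-1-(x-\bar x_c)_+$.

If $\bar x=0$, then $|\bar x_c|\le e^Bs\lesssim1$. The minimizer $x_0$ of $V$ satisfies
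$$(\bar x_c-x_0)^2\le\int(x-x_0)^2\rho_c\le\int(x-x_0)V'\rho_c=1.$$
So any $C_2\ge1+|\bar x_c|$ has the required properties. ∎

## 3. Cheeger inequality by a dominated measure

### 3.1. Proof of Theorem 2.4 and Proposition 2.2

Let $\nu(dz):=\frac12e^{-|z|}dz$. Both results rest on the following construction, which is carried out in Section 3.2.

**Proposition 3.1.** *To every smooth free ensemble $\mu$ one can assign a $C^1$ map $\Xi:\mathbb R^N\to X_{N,m}$ with the following properties.*

*(i) The Lipschitz constant of $\Xi$ is $\lesssim1$.*

*(ii) The image $\tilde\mu$ of $\nu^{\otimes N}$ under $\Xi$ satisfies $d\tilde\mu/d\mu\lesssim g(0)\Sigma$.*

*(iii) For the ensembles with potentials $\psi_i(x)+tx^2/2-h_ix$ and for fixed $z$, the point $\Xi(z)$ is continuous in $(t,h)\in[0,\infty)\times\mathbb R^N$.*

**Proof of Proposition 2.2.** Theorem A.3(b) and Lemma 2.3(i) give $g(0)\lesssim1/\Sigma$. Integrating Proposition 3.1(ii) against $\mu$ gives $1\lesssim g(0)\Sigma$. ∎

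We have no lower bound on $d\tilde\mu/d\mu$. In the next proof, continuity along the localization takes its place.

**Proof of Theorem 2.4.** Let $\tilde\mu_t$ be the measure assigned to $\mu_t$. By Propositions 3.1 and 2.2 and Theorem A.3(c), for all $t$ and all bounded Lipschitz $\varphi$,
$$\tilde\mu_t\lesssim\mu_t,\qquad\tilde\mu_t\big(|\varphi-\tilde\mu_t(\varphi)|\big)\lesssim\tilde\mu_t(|\nabla\varphi|). \tag{12}$$
By Proposition 3.1(iii), the path $t\mapsto\tilde\mu_t(\varphi)$ is continuous.

Let $\varphi$ take values in $[0,1]$, and put $E:=|\nabla\varphi|+\min(\varphi,1-\varphi)$. We claim that
$$\min\{\mu(\varphi=0),\mu(\varphi=1)\}\lesssim\mu(E). \tag{13}$$
Replacing $\varphi$ by $1-\varphi$ if necessary, assume $\tilde\mu_0(\varphi)\le\frac12$. On the event $\{\varphi(\xi)=1\}$, (4) and (12) give
$$\tilde\mu_t(1-\varphi)\lesssim\mu_t(1-\varphi)\to0\quad\text{a.s.}$$
So almost surely on this event there is a time $t$ with $\tilde\mu_t(\varphi)=\frac12$. At that time, (12) gives
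$$\tfrac12=\tilde\mu_t\big(|\varphi-\tfrac12|+\min(\varphi,1-\varphi)\big)\lesssim\tilde\mu_t(E)\lesssim\mu_t(E).$$
Thus the nonnegative martingale $\mu_t(E)$ reaches a deterministic level $c\gtrsim1$ with probability at least $\mu(\varphi=1)$. By Doob's maximal inequality, this probability is at most $\mu(E)/c$. This proves (13).

Now let $f$ be bounded and Lipschitz. Apply (13) to $\varphi=\omega((f-r)/\kappa)$ with $\kappa>0$, and integrate over $r\in\mathbb R$. This gives
$$\int\min\{\mu(f\le r),\mu(f\ge r+\kappa)\}\,dr\lesssim\mu(|\nabla f|)+\kappa.$$
As $\kappa\downarrow0$, the left side increases to $\mu(|f-\operatorname{med}f|)$, which is at least $\frac12\mu(|f-\mu(f)|)$. ∎

### 3.2. Construction of the dominated measure

We work with the centered form (3). Let $\xi_i$ be independent with densities $\rho_i$, and let $S:=\sum_i\xi_i$. Lemma 2.3(i) gives $\mathbb ES^4\lesssim\Sigma^4$, so $\mathbb E|S|\gtrsim\Sigma$ by Hölder's inequality. Since $\mathbb ES=0$, we can fix $\delta\in(0,1]$, depending only on $B$, with $\delta\gtrsim1$ and $\mathbb ES_\pm\ge2\delta\Sigma$. The Cauchy–Schwarz inequality then yields
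$$\mathbb P(S\ge\delta\Sigma)\ge\delta^2,\qquad\mathbb P(S\le-\delta\Sigma)\ge\delta^2. \tag{14}$$

We tilt each spin by a field $\sigma$ and damp it on the scale $\Sigma/\delta$:
$$\rho_{i,\sigma}(x):=\frac1{Z_i(\sigma)}\exp\Big(\sigma x-\frac{\delta^2x^2}{2\Sigma^2}\Big)\rho_i(x).$$
Here $Z_i(\sigma)$ is the normalization constant, and we put $Z(\sigma):=\prod_iZ_i(\sigma)$. Lemma 2.3 applies to $\rho_{i,\sigma}$ with the same $B$. Let $\Phi_{i,\sigma}$, $q_{i,\sigma}$ and $\tau_{i,\sigma}$ be the corresponding functions, and set $T_\sigma(x):=\sum_i\tau_{i,\sigma}(x_i)$.

**Lemma 3.2.** *For all $x\in\mathbb R^N$,*
$$\int_{\mathbb R}\frac{T_\sigma(x)}{Z(\sigma)}\,d\sigma\lesssim\Sigma\Big(1+\frac{|x|^2}{\Sigma^2}\Big).$$

**Proof.** By Markov's inequality, $\sum_i\xi_i^2\le2\Sigma^2/\delta^2$ outside an event of probability at most $\delta^2/2$. Together with (14), this gives
$$Z(\sigma)=\mathbb E\exp\Big(\sigma S-\frac{\delta^2}{2\Sigma^2}\sum_i\xi_i^2\Big)\ge\frac{\delta^2}{2e}\,e^{\delta\Sigma|\sigma|}. \tag{15}$$

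Next we show that
$$\int y^2\rho_{i,\sigma}(y)\,dy\lesssim s_i^2(1+\Sigma|\sigma|)^4. \tag{16}$$
Jensen's inequality gives $Z_i(\sigma)\ge e^{-1/2}$. If $|\sigma|s_i\le1/(2C_1)$, the left side of (16) is therefore $\lesssim s_i^2$ by Lemma 2.3(i).

For every $\sigma$, the damping ensures that $\rho_{i,\sigma}$ has variance at most $e^B\Sigma^2/\delta^2$. The variance is the $\sigma$-derivative of the mean, and at $\sigma=0$ the mean has modulus $\lesssim s_i\le\Sigma$. Hence the left side of (16) is always $\lesssim\Sigma^2(1+\Sigma|\sigma|)^2$. If $|\sigma|s_i>1/(2C_1)$, then $\Sigma^2\lesssim s_i^2\Sigma^2\sigma^2$, and (16) follows in this case too.

By Lemma 2.3(ii) and (16),
$$T_\sigma(x)\lesssim|x|^2+\Sigma^2(1+\Sigma|\sigma|)^4.$$
Divide by $Z(\sigma)$, use (15), and integrate. ∎

**Proof of Proposition 3.1.** Given $z\in\mathbb R^N$, put $p_i:=\nu((-\infty,z_i])\in(0,1)$. We define $(x,\sigma)$ by the equations
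$$\Phi_{i,\sigma}(x_i)=p_i\quad(1\le i\le N),\qquad\sum_ix_i=0. \tag{17}$$
The definition of the Stein kernel gives
$$\partial_\sigma\Phi_{i,\sigma}=-\tau_{i,\sigma}\rho_{i,\sigma}<0.$$
So the quantile $\Phi_{i,\sigma}^{-1}(p_i)$ is strictly increasing in $\sigma$. It tends to $\pm\infty$ as $\sigma\to\pm\infty$, because $\rho_i$ has full support. Hence (17) has exactly one solution, and we set $\Xi(z):=x$.

Differentiating (17), we find
$$dp_i=\rho_{i,\sigma}(x_i)\big(dx_i-\tau_{i,\sigma}(x_i)\,d\sigma\big),\qquad\sum_idx_i=0. \tag{18}$$
The forms in parentheses sum to $-T_\sigma(x)\,d\sigma$. The bijection $(x_1,\dots,x_{N-1},\sigma)\mapsto p$ therefore has Jacobian determinant of modulus
$$T_\sigma(x)\prod_i\rho_{i,\sigma}(x_i)>0. \tag{19}$$
In particular it is a diffeomorphism onto $(0,1)^N$, and $\Xi$ is $C^1$.

(i) By the choice of $\nu$, we have $dp_i=\min(p_i,1-p_i)\,dz_i=q_{i,\sigma}(x_i)\,dz_i$. Using (18) and Lemma 2.3(ii), (iii), we obtain
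$$\begin{aligned}|dx|^2&\lesssim\sum_i\frac{dx_i^2}{\tau_{i,\sigma}}+T_\sigma\,d\sigma^2=\sum_i\frac{(dx_i-\tau_{i,\sigma}\,d\sigma)^2}{\tau_{i,\sigma}}\\&=\sum_i\frac{(q_{i,\sigma}/\rho_{i,\sigma})^2}{\tau_{i,\sigma}}\,dz_i^2\lesssim|dz|^2.\end{aligned}$$

(ii) Under $\nu^{\otimes N}$ the vector $p$ is uniform, so (19) is the joint density of $(x_1,\dots,x_{N-1},\sigma)$. On $X_{N,0}$ the factors $e^{\sigma x_i}$ multiply to one. Integrating out $\sigma$ and comparing with (3), we get
$$\frac{d\tilde\mu}{d\mu}(x)=g(0)\exp\Big(-\frac{\delta^2|x|^2}{2\Sigma^2}\Big)\int\frac{T_\sigma(x)}{Z(\sigma)}\,d\sigma.$$
The Gaussian factor absorbs the quadratic growth in Lemma 3.2, so the right side is $\lesssim g(0)\Sigma$.

(iii) The constant $\delta$ does not depend on $(t,h)$. By dominated convergence, all the integrals in the construction are jointly continuous in their parameters. The field $\sigma_*$, the quantiles and the solution $\sigma$ of (17) are roots of jointly continuous, strictly monotone functions. They are therefore continuous in $(t,h)$, and so are $\Sigma$ and the centering translation $(m_i)$. This proves (iii). ∎

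## Appendix: Standard criteria and estimates

For a Borel set $A$ with $r$-neighborhood $A_r$, let $\mu^+(A):=\liminf_{r\downarrow0}\mu(A_r\setminus A)/r$.

**Theorem A.1 ([1, 2]).** *An absolutely continuous probability measure $\mu$ on a Euclidean space satisfies the GI with constant $\varrho$ if and only if $\mu^+(A)\ge\sqrt\varrho\,\mathcal I(\mu(A))$ for all Borel sets $A$. In that case it satisfies the LSI with constant $\varrho$.*

**Theorem A.2 (Bakry–Ledoux criterion and bounded perturbations).** *Let $\mu\propto e^{-E}$, where $E(y)-\varrho|y|^2/2$ is convex. Then $\mu$ satisfies the GI with constant $\varrho$. Any probability measure $\pi$ with $R^{-1}\mu\le\pi\le R\mu$ satisfies the GI with constant $\varrho/R^4$.*

The first statement is from [1]. The second follows from Theorem A.1, since $\pi^+\ge R^{-1}\mu^+$ and, by concavity and symmetry of $\mathcal I$, also $\mathcal I(\mu(A))\ge R^{-1}\mathcal I(\pi(A))$.

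**Theorem A.3.** *The following hold with a universal constant $C$.*

*(a) (Bobkov [8, Section 4].) A log-concave density $\rho$ on $\mathbb R$ with variance $s^2$ and distribution function $\Phi$ satisfies $\rho\le C/s$ and $\min(\Phi,1-\Phi)\le Cs\rho$.*

*(b) (Bobkov and Chistyakov [9, Theorem 1].) Bounded probability densities on $\mathbb R$ satisfy*
$$\|\rho_1*\cdots*\rho_N\|_\infty^{-2}\ge e^{-1}\sum_i\|\rho_i\|_\infty^{-2}.$$

*(c) (Bobkov and Houdré [10].) For $\nu(dz)=\frac12e^{-|z|}dz$, every $N$ and every bounded Lipschitz $F$,*
$$\nu^{\otimes N}\big(|F-\nu^{\otimes N}(F)|\big)\le C\,\nu^{\otimes N}(|\nabla F|).$$

## References

[1] Bakry, D. and Ledoux, M. (1996). Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. *Invent. Math.* **123** 259–281.

[2] Barthe, F. and Maurey, B. (2000). Some remarks on isoperimetry of Gaussian type. *Ann. Inst. H. Poincaré Probab. Statist.* **36** 419–434.

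[3] Barthe, F. and Milman, E. (2013). Transference principles for log-Sobolev and spectral-gap with applications to conservative spin systems. *Comm. Math. Phys.* **323** 575–625.

[4] Bauerschmidt, R. and Bodineau, T. (2019). A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* **276** 2582–2588.

[5] Bauerschmidt, R., Bodineau, T. and Dagallier, B. Kawasaki dynamics beyond the uniqueness threshold. arXiv:2310.04609.

[6] Bizeul, P., Klartag, B. and Lehec, J. Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.

[7] Bobkov, S. G. (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. *Ann. Probab.* **25** 206–214.

[8] Bobkov, S. G. (1999). Isoperimetric and analytic inequalities for log-concave probability measures. *Ann. Probab.* **27** 1903–1921.

[9] Bobkov, S. G. and Chistyakov, G. P. (2014). Bounds on the maximum of the density for sums of independent random variables. *J. Math. Sci.* **199** 100–106.

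[10] Bobkov, S. G. and Houdré, C. (1997). Isoperimetric constants for product probability measures. *Ann. Probab.* **25** 184–205.

[11] Caputo, P. (2003). Uniform Poincaré inequalities for unbounded conservative spin systems: the non-interacting case. *Stochastic Process. Appl.* **106** 223–244.

[12] Chafaï, D. (2003). Glauber versus Kawasaki for spectral gap and logarithmic Sobolev inequalities of some unbounded conservative spin systems. *Markov Process. Related Fields* **9** 341–362.

[13] Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* **23** 532–569.

[14] Ellis, R. S., Monroe, J. L. and Newman, C. M. (1976). The GHS and other correlation inequalities for a class of even ferromagnets. *Comm. Math. Phys.* **46** 167–182.

[15] Engen, S. and Lillegård, M. (1997). Stochastic simulations conditioned on sufficient statistics. *Biometrika* **84** 235–240.

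[16] Fathi, M. and Menz, G. Hydrodynamic limit for conservative spin systems with super-quadratic, partially inhomogeneous single-site potential. arXiv:1405.3327.

[17] Grunewald, N., Otto, F., Villani, C. and Westdickenberg, M. G. (2009). A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. *Ann. Inst. H. Poincaré Probab. Statist.* **45** 302–351.

[18] Klartag, B. and Lehec, J. Isoperimetric inequalities in high-dimensional convex sets. arXiv:2406.01324.

[19] Kwon, Y. and Menz, G. (2020). Uniform LSI for the canonical ensemble on the 1D-lattice with strong, finite-range interaction. *ESAIM Probab. Stat.* **24** 341–373.

[20] Landim, C., Panizo, G. and Yau, H.-T. (2002). Spectral gap and logarithmic Sobolev inequality for unbounded conservative spin systems. *Ann. Inst. H. Poincaré Probab. Statist.* **38** 739–777.

[21] Lindqvist, B. H. and Taraldsen, G. (2005). Monte Carlo conditioning on a sufficient statistic. *Biometrika* **92** 451–464.

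[22] Menz, G. (2011). LSI for Kawasaki dynamics with weak interaction. *Comm. Math. Phys.* **307** 817–860.

[23] Menz, G. and Otto, F. (2013). Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential. *Ann. Probab.* **41** 2182–2224.

[24] OpenAI (2026). A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint, github.com/openai/math.

[25] Varadhan, S. R. S. (1993). Nonlinear diffusion limit for a system with nearest neighbor interactions II. In *Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals*. Pitman Res. Notes Math. Ser. **283** 75–128.
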